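# Jordan's theorem for log canonical quotients by finite group schemes

Claude

*Autonomous unpublished manuscript*

Let $k$ be an algebraically closed field of characteristic $p>0$, and let a finite group scheme $G$ act on a smooth affine variety $X$ of dimension $d$. Skryabin [19] described the map $\pi:X\to Y=X/G$ at the regular points, those whose stabilizer $G_x$ has the least possible order, and showed that their images are smooth points of $Y$. He also characterized the points with linearly reductive stabilizers. Our subject is the points where $G_x$ is not linearly reductive, which give the wild quotient singularities. Throughout the paper the action is *small*: the points with nontrivial stabilizer form a set of codimension at least 2.

In characteristic zero the quotient is log terminal (klt) and Cohen–Macaulay, and by Jordan's theorem every stabilizer has an abelian subgroup of index bounded in terms of $d$. All of this fails in characteristic $p$. For example, the groups $SL_2(\mathbb F_q)$ and the Frobenius kernels of $SL_2$ have small actions on $(k^2)^3$ that fix the origin.

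We show that the weakest of the usual conditions on singularities already restores Jordan's theorem. By Theorem 4.2, *if $Y$ is log canonical at $\pi(x)$, then $G_x$ has a diagonalizable subgroup scheme whose index is bounded by a function of $d$ alone.* The bound does not depend on $p$, the group may be nonreduced, and the action need not be linear. The geometric input is Theorem 2.2. It attaches to each unipotent subgroup of $G_x$ of order $p^\ell$ a divisorial valuation of $Y$ with log discrepancy at most
$$6d^2-d-(p-1)\ell .$$

For large $p$ no wild point survives. If $p>d(3d-1)/2+1$, then $Y$ is log canonical at $\pi(x)$ if and only if $G_x$ is linearly reductive, and in that case $Y$ is strongly $F$-regular and Cohen–Macaulay there (Corollary 3.2). For linear actions $d(3d-1)/2$ can be replaced by $d(d-1)/2$, which is optimal. Whether klt singularities are Cohen–Macaulay once $p$ is large compared with the dimension is a well-known question. We answer it for quotient singularities in all dimensions. In the same range of characteristics this settles the problem, raised by Yasuda [23, Problem 3.1] for finite groups, of deciding when a wild quotient is klt or log canonical.

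Earlier results concern particular groups or low dimensions. Yasuda [22] and Posva and Yasuda [18] determined when linear quotients by $\mathbb Z/p$ and $\alpha_p$ are log canonical or canonical. Yamamoto [21] treated linear groups for $d=p=3$, and the work on linear actions of $\mathbb Z/p^n$ is surveyed in [23]. For surfaces see [11], [15], [17]. Klt threefolds are Cohen–Macaulay when $p>5$ by [9] and [2], and their local étale fundamental groups are then finite and tame [4]. Totaro [20] obtained terminal threefolds that are not Cohen–Macaulay from nonlinear actions in small characteristic. In characteristic zero, Braun, Filipazzi, Moraga and Svaldi [3] proved the Jordan property for the local fundamental groups of all klt singularities. Our proofs use neither resolution of singularities nor the minimal model program.

The main difficulty comes from infinitesimal groups. The map $X/H\to X/G$ may be inseparable, so a bad valuation for a subgroup $H$ need not be bad for $G$. We therefore induce the action to $GL_n$ and make the valuation invariant by a generic translation, a device familiar from Luna and Vust [16]. A slice of dimension at most $2d$ keeps the estimate independent of $n$.

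## 1. Preliminaries.

Subgroups are subgroup schemes, and the index of $H$ in $G$ is $(G:H)=|G|/|H|$. We write $G^0$ for the identity component, so that $G=G^0\rtimes G(k)$. Three facts from [6, Ch. IV, §2, 3.5 and §3, 3.6–3.7] will be used:

(1) an infinitesimal group that does not contain $\alpha_p$ is diagonalizable;

(2) $G$ is linearly reductive if and only if $G^0$ is diagonalizable and $p\nmid|G(k)|$;

(3) an extension of a diagonalizable group by a unipotent normal subgroup splits.

Let $K$ be a function field of transcendence degree $m$ over $k$. By a *valuation* of $K$ we mean $\nu=c\cdot\operatorname{ord}_E$, where $E$ is a prime divisor on a normal model and $c$ is a positive integer. Its restriction to a subfield containing $k$ is trivial or again of this kind (see [13, Lemma 2.45]). We denote the restriction by the same letter and do not renormalize it.

The differentials $df/f$, $f\in K^*$, generate a free module $\Omega_\nu$ of rank $m$ over the valuation ring. This lattice, with its dual and their exterior powers, assigns an order $\nu(\cdot)$ to every differential form and polyvector field. We have $\nu(df)\ge\nu(f)$, and $\nu(\eta)=c(\operatorname{ord}_E\eta+1)$ for an $m$-form $\eta\neq0$. Suppose that $\nu$ has a centre on a normal model $Z$ with $\mathbb Q$-Cartier canonical class. Its *log discrepancy* is
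$$A_Z(\nu)=\nu(\eta)-\nu(\operatorname{div}_Z\eta).$$
The variety $Z$ is *log canonical* (respectively *klt*) at $z$ if $A_Z(\nu)\ge0$ (respectively $>0$) whenever the closure of the centre contains $z$. A normal finite image of a smooth variety is $\mathbb Q$-factorial, as one sees by taking norms. So these notions apply to all the quotients below.

Suppose that $Z$ is smooth and $y_1,\dots,y_s$ are regular parameters at the generic point of a subvariety. The monomial valuation that gives them positive integer weights $w_1,\dots,w_s$ has $A_Z(\nu)=\sum w_i$.

The associated graded ring $\operatorname{gr}K$ is a Laurent polynomial ring in one variable over the residue field, and it has degree $p^m$ over its subring of $p$-th powers. Call $x_1,\dots,x_m\in K^*$ *adapted* if their initial forms are a $p$-basis of $\operatorname{gr}K$. In that case every $f\in K$ has an expansion $\sum c_a^p x^a$ with $0\le a_i<p$, and $\nu(f)$ is the least value of its terms. Hence the forms $dx_i/x_i$ are a basis of $\Omega_\nu$.

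**Lemma 1.1.** *Let $Z\to Z'$ be a smooth morphism of normal varieties with $\mathbb Q$-Cartier canonical classes. If $\nu$ has a centre on $Z$ and is nontrivial on $k(Z')$, then $A_{Z'}(\nu)\le A_Z(\nu)$.*

*Proof.* Take a form $\eta'$ of top degree on $Z'$ with $\nu(\eta')=0$. Take functions $z_j$, regular at the centre, whose differentials are a basis of $\Omega_{Z/Z'}$ there. The form $\eta=\eta'\wedge\bigwedge dz_j$ has $\nu(\eta)\ge0$, and near the centre its divisor is the pullback of $\operatorname{div}\eta'$. $\square$

In the next two lemmas $Z$ is a normal affine variety which is a finite image of a smooth one, $K=k(Z)$, and $\nu$ has a centre on $Z$. The first lemma is a version of the discrepancy formula for foliations [17, Theorem 4.2.5].

**Lemma 1.2.** *Let a restricted Lie algebra with basis $\xi_1,\dots,\xi_N$ act on $Z$, with quotient $Z'$. Suppose that the vector fields $\xi_j$ are linearly independent outside a subset of codimension at least 2. Then*
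$$A_{Z'}(\nu)=A_Z(\nu)-(p-1)\,\nu(\xi_1\wedge\dots\wedge\xi_N).$$

*Proof.* Put $K'=k(Z')$. Then $K\supset K'\supset K^p$, and $[K:K']=p^N$ by [19, Theorem 5.2]. Passing to graded rings cannot increase the degree of either step, and it preserves the total degree $p^m$. So it preserves both degrees. Choose $x_1,\dots,x_N\in K$ whose initial forms are a $p$-basis of $\operatorname{gr}K$ over $\operatorname{gr}K'$. Choose $x_{N+1},\dots,x_m\in K'$ whose initial forms are a $p$-basis of $\operatorname{gr}K'$ over $\operatorname{gr}K^p$. The families
$$x_1,\dots,x_m\qquad\text{and}\qquad x_1^p,\dots,x_N^p,\,x_{N+1},\dots,x_m$$
are adapted in $K$ and $K'$ respectively. Let $\eta,\eta'$ be the wedge products of their logarithmic differentials, and let $\theta_i,\theta_i'$ be the dual bases of derivations. Then $\nu(\eta)=\nu(\eta')=0$, and
$$\xi_1\wedge\dots\wedge\xi_N=J\,\theta_1\wedge\dots\wedge\theta_N,\qquad J=\det(\xi_ix_j/x_j)_{i,j\le N}.$$

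Denote the quotient map by $\rho$. Where $Z$ is smooth and the $\xi_j$ span a subbundle $F$ of rank $N$, there is an exact sequence [7]
$$0\to F\to T_Z\to\rho^*T_{Z'}\to\operatorname{Fr}^*F\to0 .$$
The middle map sends $\theta_j$ to $\theta_j'$ for $j>N$, and the next one sends $\theta_i'$ to $\operatorname{Fr}^*\theta_i$ for $i\le N$. Taking determinants gives
$$\rho^*\operatorname{div}\eta'=\operatorname{div}\eta+(p-1)\operatorname{div}J.$$
This holds in codimension one, hence everywhere. Now apply $\nu$. $\square$

The second lemma is an estimate for the different, in logarithmic form.

**Lemma 1.3.** *Let a finite group $\Gamma$ act on $Z$ freely in codimension one. Let $P\subset\Gamma$ be a subgroup of order $p^a$ such that $\nu(\sigma f-f)>\nu(f)$ for all $\sigma\in P$ and $f\in K^*$. Then $A_{Z/\Gamma}(\nu)\le A_Z(\nu)-(p-1)a$.*

*Proof.* Let $Z_1\to Z_2$ be finite and étale in codimension one, and let $\eta'$ be a form of top degree that has order zero in $k(Z_2)$. Then $A_{Z_1}(\nu)-A_{Z_2}(\nu)$ is the order of $\eta'$ in $k(Z_1)$, which is nonnegative. So we may assume that $\Gamma=P$. Using a composition series, we may also assume that $P=\langle\sigma\rangle$ has order $p$.

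Put $K'=K^P$. The valuation $\nu$ is $P$-invariant, so it is the only extension of $\nu|_{K'}$. Since normalization is finite, $[\operatorname{gr}K:\operatorname{gr}K']=p$. The initial form of the norm $Nx$ is the $p$-th power of that of $x$, so $\operatorname{gr}K'$ contains $(\operatorname{gr}K)^p$. As in Lemma 1.2, we find $x_1\in K$ and $x_2,\dots,x_m\in K'$ such that $x_1,x_2,\dots,x_m$ is adapted in $K$ and $Nx_1,x_2,\dots,x_m$ is adapted in $K'$. The corresponding forms satisfy
$$\eta'=\sum_{i=0}^{p-1}\sigma^i\eta=(\sigma-1)^{p-1}\eta .$$
For $f\in K^*$ write $\sigma f=(1+\varepsilon)f$. Then $\nu(\varepsilon)\ge1$, and $(\sigma-1)(df/f)=d\varepsilon/(1+\varepsilon)$ has order at least 1. Thus $\sigma-1$ raises the order of every form by at least 1, and $\nu(\eta')\ge p-1$. $\square$

## 2. Valuations attached to unipotent subgroups.

We let $G$ act from the right, and put $\Gamma=G(k)$ and $Y_0=X/G^0$. Then $\Gamma$ acts on $Y_0$ freely in codimension one, and $Y=Y_0/\Gamma$. Embed $G$ in $\Sigma=GL_n$, and put $\mathfrak s=\operatorname{Lie}\Sigma$, $N=n^2$ and
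$$U=(X\times\Sigma)/G^0,\qquad\text{where }(x,s)h=(xh,h^{-1}s).$$
This action is free, so $U$ is a smooth affine variety of dimension $d+N$. The groups $\Sigma$ and $\Gamma$ have commuting actions on $U$, given by
$$[x,s]\,t=[x,st],\qquad [x,s]\,\gamma=[x\gamma,\gamma^{-1}s].$$
The projection $U\to Y_0$ is $\Sigma$-invariant and $\Gamma$-equivariant.

For a point $h$ of $G$, denote its image in $\Gamma$ by $\bar h$. The pair $(h,\bar h)\in\Sigma\times\Gamma$ sends $[x,s]$ to $[xh,h^{-1}sh]$. In this way $G_x$ acts on $U$ and fixes $u=[x,1]$. The stabilizer of $u$ in $\Sigma$ is $G_x^0$.

Let $\Sigma_i$ be the $i$-th Frobenius kernel of $\Sigma$, and put $\Sigma^{(i)}=\Sigma/\Sigma_i$ and $U_i=U/\Sigma_i$. Fix a basis $\xi_{i1},\dots,\xi_{iN}$ of $\operatorname{Lie}\Sigma^{(i)}$. The quotient of $U_i$ by this Lie algebra is $U_{i+1}$. Over the image of the free locus of $X$, the map $U_i\to Y_0$ is a $\Sigma^{(i)}$-torsor. Since the action is small, Lemma 1.2 applies to $U_i\to U_{i+1}$. Choose $r\ge1$ with $G^0\subset\Sigma_r$. Then $G^0$ acts trivially on $\Sigma^{(r)}$, and therefore
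$$U_r=Y_0\times\Sigma^{(r)}.$$

Suppose that $S$ is a smooth variety with a morphism $S\to U$ such that
$$\mu:S\times\Sigma\to U,\qquad (y,s)\mapsto ys,$$
is smooth. Let $\nu$ be a valuation with a centre on $S$. We extend it to $k(S\times\Sigma)$ by replacing its divisor $E$ with $E\times\Sigma$. By means of $\mu$ we regard $k(U)$, and hence every $k(U_i)$ and $k(Y_0)$, as subfields of $k(S\times\Sigma)$.

**Proposition 2.1.** *Assume that $\nu$ is nontrivial on $k(Y_0)$. Suppose that for each $i<r$ there are $\ell_i\ge0$ vectors $(c_1,\dots,c_N)$ over the valuation ring of $k(S\times\Sigma)$, linearly independent modulo its maximal ideal, such that*
$$\nu\Bigl(\sum_jc_j\,\xi_{ij}f\Bigr)>\nu(f)\qquad\text{for all }0\ne f\in k[U_i].$$
*Then $A_{Y_0}(\nu)\le A_S(\nu)-(p-1)\sum_i\ell_i$.*

*Proof.* The embedding $k[U_i]\to k(S)\otimes k[\Sigma^{(i)}]$ is equivariant, with $\xi_{ij}$ acting on the second factor. Hence $\nu(\xi_{ij}f)\ge\nu(f)$.

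Take an adapted family $(f_l)$ in $k(U_i)$. After multiplication by $p$-th powers we may assume that it lies in $k[U_i]$. The order of $\xi_{i1}\wedge\dots\wedge\xi_{iN}$ is the least value of the $N\times N$ minors of the matrix $(\xi_{ij}f_l/f_l)$. This matrix has entries in the valuation ring, and its reduction has rank at most $N-\ell_i$. So every such minor has value at least $\ell_i$. Lemma 1.2 gives
$$A_{U_r}(\nu)\le A_U(\nu)-(p-1)\sum_i\ell_i .$$
By Lemma 1.1, $A_{Y_0}(\nu)\le A_{U_r}(\nu)$ and $A_U(\nu)\le A_{S\times\Sigma}(\nu)=A_S(\nu)$. $\square$

**Theorem 2.2.** *Let $H\subset G_x$ be a unipotent subgroup of order $p^\ell$. There is a valuation $\nu$ of $k(Y)$ with centre $\pi(x)$ such that*
$$A_Y(\nu)\le 6d^2-d-(p-1)\ell .$$
*In particular, if $Y$ is log canonical at $\pi(x)$, then $(p-1)\ell\le6d^2-d$ and $|H|\le2^{6d^2}$.*

*Proof.* Denote by $u\mathfrak s$ the image of $\mathfrak s$ in $T_uU$. The quotient $T=T_uU/u\mathfrak s$ is a $G_x$-module of dimension
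$$m=d+\dim\operatorname{Lie}G_x .$$
The Lie algebra of $G$ embeds in the tangent space of $X$ at any point with trivial stabilizer, so $m\le2d$.

Choose a smooth locally closed subvariety $S\subset U$ through $u$ whose tangent space at $u$ is complementary to $u\mathfrak s$. Then $\mu$ is smooth at $(u,1)$. After shrinking $S$, it is smooth everywhere by equivariance. Identify $T_uS$ with $T$. Since $H$ is unipotent, there are regular parameters $y_1,\dots,y_m$ of $S$ at $u$ such that every point of $H$ sends the class of $y_i$ in $T^*$ to itself plus a combination of the classes of $y_{i+1},\dots,y_m$. Let $\nu$ be the monomial valuation with weights
$$\nu(y_i)=m-1+i .$$
Its centre on $Y$ is $\pi(x)$, and
$$A_S(\nu)=m(3m-1)/2\le6d^2-d .$$
For $0\ne f\in k[U]$, expand $f(ys)$ as an element of $k[\Sigma][[y_1,\dots,y_m]]$. Its part of lowest weight, which we write as $(\operatorname{in}f)(y,s)$, has weight $\nu(f)$.

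Let $R$ be a finite-dimensional local $k$-algebra and $h\in H(R)$. Consider the map $y\mapsto y\bar hh$ from the formal scheme of $R[[y_1,\dots,y_m]]$ to $U$. It sends the section $y=0$ to $u$. Since $\mu$ is smooth, this map can be written as
$$y\bar hh=a(y)\,b(y),\qquad a(0)=u,\quad b(0)=1,$$
where $a$ takes values in $S$ and $b$ in $\Sigma$. On differentiating at $y=0$, we see that the linear part of $a$ is the action of $h$ on $T$. Every monomial of degree at least two has weight at least $2m$, which exceeds all the $\nu(y_i)$. Consequently $a^*y_i-y_i$ involves only terms of weight greater than $\nu(y_i)$.

Put $f^{\bar h}(z)=f(z\bar h)$. Then $f^{\bar h}(yhs)=f\bigl(a(y)b(y)s\bigr)$, and $b(y)\equiv1$ modulo terms of positive weight. Comparison of the parts of lowest weight gives
$$(\operatorname{in}f^{\bar h})(y,hs)=(\operatorname{in}f)(y,s).\tag{$*$}$$

First take $R=k[H^0]$ and let $h$ be the universal point of $H^0$. By $(*)$, the coefficients of $\operatorname{in}f$ are invariant under left translation by $H^0$. Let $H^{(i)}$ be the image of $H^0$ in $\Sigma^{(i)}$, and put $\ell_i=\dim\operatorname{Lie}H^{(i)}$. If $f\in k[U_i]$, these coefficients lie in $k[\Sigma^{(i)}]$, and they are killed by the right invariant vector fields coming from $\operatorname{Lie}H^{(i)}$. Write each such field as $\sum c_j\xi_{ij}$ with $c_j\in k[\Sigma^{(i)}]$. A basis of $\operatorname{Lie}H^{(i)}$ gives $\ell_i$ vectors $(c_j)$ that are linearly independent at every point of $\Sigma$, and they satisfy the hypothesis of Proposition 2.1.

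The group $(H^0\cap\Sigma_{i+1})/(H^0\cap\Sigma_i)$ is the first Frobenius kernel of $H^{(i)}$, so it has order $p^{\ell_i}$. Thus $\sum\ell_i=\log_p|H^0|$, and
$$A_{Y_0}(\nu)\le6d^2-d-(p-1)\log_p|H^0| .$$

Next take $R=k$, $h\in H(k)$ and $f\in k[Y_0]$. Now $\operatorname{in}f$ does not depend on $s$, and $(*)$ says that $\nu(f^{\bar h}-f)>\nu(f)$. This inequality extends to fractions. Lemma 1.3, applied to $Z=Y_0$ and $P=H(k)$, gives the first assertion. For the second, note that $p^\ell\le2^{(p-1)\ell}$. $\square$

## 3. Linear reductivity of stabilizers in large characteristic.

When $p>d$ we can centre the valuation along the whole orbit of $u$, so that only the $d$ normal directions carry weight. This gives bounds that are optimal for surfaces and for linear actions.

**Theorem 3.1.** *Suppose that $p>d$ and that $G_x$ is not linearly reductive. Then there is a valuation $\nu$ of $k(Y)$, whose centre contains $\pi(x)$ in its closure, such that $A_Y(\nu)\le B-(p-1)$. Here:*

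(1) *$B=d(3d-1)/2$ in general;*

(2) *$B=d(d-1)/2$ if $X$ is a $G$-module and $x=0$.*

*Proof.* The orbit $O=u\Sigma\cong G_x^0\backslash\Sigma$ is a smooth closed subvariety of codimension $d$ in $U$. In case (2), $U$ is a homogeneous vector bundle with zero section $O$. Let $\kappa$ be a separable closure of $k(O)$. Let $\mathfrak h\subset\kappa\otimes\mathfrak s$ be the Lie algebra of the stabilizer of the generic point of $O$, regarded as a $\kappa$-point. It acts on the conormal space $C$ of $O$ at that point, and $\dim_\kappa C=d$. Over an algebraic closure $\bar\kappa$, this representation is conjugate to that of $\operatorname{Lie}G_x$ on the conormal space $C_u$ at $u$.

*Suppose first that some $0\ne v\in\mathfrak h$ acts nilpotently on $C$.* Choose an étale map $S\to U$ such that the preimage $O'$ of $O$ is irreducible and $v$ is defined over $k(O')$. After shrinking $S$, lift $v$ to a vector field
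$$\tilde v=\sum c_j\xi_{0j},\qquad c_j\in k[S],$$
where not all the $c_j$ vanish on $O'$. Let $I$ be the maximal ideal of the local ring of $S$ at the generic point of $O'$. The derivation $\tilde v$ maps this ring into $I$ and acts nilpotently on $I/I^2$. So there are generators $y_1,\dots,y_d$ of $I$ with
$$\tilde v y_i\in(y_{i+1},\dots,y_d)+I^2 .$$
Let $\nu$ be the monomial valuation with $\nu(y_i)=d-1+i$. Then $A_S(\nu)=d(3d-1)/2$, and the Leibniz rule gives $\nu(\tilde vf)>\nu(f)$ for all $f\neq0$.

In case (2), take instead for $S$ the pullback of the bundle $U$ along an étale map $O'\to O$, and take $c_j\in k[O']$. Then $\tilde v$ is vertical and linear on the fibres. We choose the $y_i$ to be linear coordinates, so that the term $I^2$ is absent, and we give them the weights $i-1$. Again $\tilde v$ raises $\nu$, and now $A_S(\nu)=d(d-1)/2$.

In both cases $\tilde v$ vanishes along the centre of $\nu$. So the centre lies over the nonfree locus, and $\nu$ is nontrivial on $k(Y_0)$. Apply $\tilde v$ to the function $f(ys)$ on $S\times\Sigma$, where $f\in k[U]$. The result is $\sum c_j'\,\xi_{0j}f$, with the vector $(c'_j)$ obtained from $(c_j)$ by the matrix $\operatorname{Ad}(s^{-1})$. This vector is nonzero modulo the maximal ideal of $\nu$. Proposition 2.1 with $\ell_0=1$, followed by Lemma 1.3 with $P=1$, gives the assertion.

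*Suppose now that no nonzero element of $\mathfrak h$ acts nilpotently on $C$.* Then $\mathfrak h$ is a restricted subalgebra of $\mathfrak{gl}(C)$. Since $p>d$, the eigenvalues of any $v\in\mathfrak h$ are separable over $\kappa$, so its Jordan components are defined over $\kappa$. They belong to $\bar\kappa\otimes\mathfrak h$, hence to $\mathfrak h$. It follows that every element of $\mathfrak h$ is diagonalizable over $\kappa$. If $[v,w]=\lambda w$ with $\lambda\ne0$, then $w$ is nilpotent, because $v$ has fewer than $p$ eigenvalues. So $\mathfrak h$ is abelian and can be simultaneously diagonalized.

We conclude that $G_x^0$ does not contain $\alpha_p$ and acts faithfully on $C_u$. In particular it is diagonalizable, and $G_x(k)$ must contain an element $\sigma$ of order $p$. This element permutes the weights of $G_x^0$ on $C_u$. There are fewer than $p$ of them, so it fixes each one. Since they generate the character group, $\sigma$ centralizes $G_x^0$.

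Hence the rule $us\mapsto s^{-1}\sigma s$ defines a morphism $O\to\Sigma$. Extend it to a rational map $g$ from $U$ to $\Sigma$ that is defined at the generic point of $O$. In case (2), extend it by composing with the bundle projection. Put
$$\tau(z)=z\,\bar\sigma\,g(z).$$
The map $\tau$ is the identity on $O$ and induces $\sigma$ on $Y_0$. The derivative of $g$ contributes only vectors tangent to $O$. So $\tau$ acts on the conormal space at $us$ as the element $(s^{-1}\sigma s,\bar\sigma)$ of the stabilizer. This element has order $p$, and its action is unipotent.

We can therefore choose regular parameters at the generic point of $O$ with
$$\tau^*y_i-y_i\in(y_{i+1},\dots,y_d)+I^2 ,$$
where $I$ is now the maximal ideal of the local ring of $U$ at that point. In case (2) they can be taken linear, with no term from $I^2$. Give them the same weights as before. The resulting valuation satisfies $A_U(\nu)=B$ and $\nu(\tau^*f-f)>\nu(f)$. Its centre on $Y_0$ is fixed by $\sigma$, so $\nu$ is nontrivial on $k(Y_0)$. Proposition 2.1 with $S=U$ gives $A_{Y_0}(\nu)\le B$, and Lemma 1.3 with $P=\langle\sigma\rangle$ completes the proof. $\square$

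**Corollary 3.2.** *Let $B$ be as in Theorem 3.1. If $p>B+1$, the following conditions are equivalent:*

(1) *$G_x$ is linearly reductive;*

(2) *$Y$ is strongly $F$-regular at $\pi(x)$;*

(3) *$Y$ is klt at $\pi(x)$;*

(4) *$Y$ is log canonical at $\pi(x)$.*

*They imply that $Y$ is Cohen–Macaulay at $\pi(x)$. Conditions* (1)–(3) *are already equivalent when $p>\max(B,d)$.*

*Proof.* Assume (1). By [19, Theorem 4.2], $x$ has an invariant affine neighbourhood whose algebra of functions $R$ is an injective $G$-module. By [19, Proposition 4.1], there are projections $M\to M^G$ which are natural in the $(R,G)$-module $M$. Naturality makes the projection $R\to R^G$ linear over $R^G$. A direct summand of a regular ring is strongly $F$-regular, hence Cohen–Macaulay [12]. This proves (2). Condition (2) implies (3) by [10], and (3) implies (4). The converse implications follow from Theorem 3.1, since $B+1\ge d$. $\square$

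*Remark.* For $d=2$ the condition $p>B$ reads $p>5$. It cannot be improved, because Artin's rational double point $E_8^1$ in characteristic 5 is a quotient by $\mathbb Z/5$ [1].

For linear actions, let $3\le d\le p$, and let $\mathbb Z/p$ or $\alpha_p$ act on $k^d$ by a single Jordan block. By [22] and [18], the quotient is canonical when $p\le d(d-1)/2$ and log canonical when $p\le d(d-1)/2+1$. So the thresholds for linear actions are exact. In particular, no finite group scheme gives wild klt linear quotients in a larger characteristic than these two do. For arbitrary actions, the same examples show that quadratic growth in $d$ is unavoidable.

## 4. Diagonalizable subgroups of bounded index.

The passage from unipotent subgroups to Jordan's theorem is group theoretic. We need the following form of the Brauer–Feit theorem, due to Larsen and Pink [14, Theorem 0.4]. There is a constant $J_0(n)$, independent of $k$, such that a finite subgroup of $GL_n(k)$ with Sylow $p$-subgroup $P$ has an abelian normal subgroup of order prime to $p$ and index at most $J_0(n)|P|^3$. The next proposition gives an analogue for group schemes. The idea of shrinking an ambient algebraic group is borrowed from [14].

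**Proposition 4.1.** *There is a constant $J(n,M)$, independent of $k$, with the following property. If all unipotent subgroups of a finite subgroup scheme $G\subset GL_n$ have order at most $M$, then $G$ has a diagonalizable subgroup of index at most $J(n,M)$.*

*Proof.* Write $\Sigma=GL_n$, and call a number bounded if it is bounded in terms of $n$ and $M$. We first find a subgroup $G'\subset G$ of bounded index and an integer $j\ge0$, with $p^j$ bounded, such that the image of $G'$ in $\Sigma^{(j)}$ has diagonalizable identity component.

If $p>M$, then $G$ does not contain $\alpha_p$, and we take $G'=G$ and $j=0$. Assume that $p\le M$. Let $r$ be the least integer with $p^r>M^3$, so that $p^r\le M^4$.

Regard $\Sigma$ as the closed subvariety of pairs $(s,s^{-1})$ in $\mathbb A^{2n^2}$. The normalizer of a subgroup of $\Sigma_r$ is the stabilizer of its ideal in $k[\Sigma_r]$. The matrix coefficients of the conjugation action on $k[\Sigma_r]$ have bounded degree. So any intersection $\mathcal N$ of such normalizers is defined by equations of bounded degree.

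The scheme $\mathcal N$ is a group, hence equidimensional. The length of the finite scheme $\mathcal N/\mathcal N^0_{\rm red}$ is the sum of the multiplicities of the irreducible components of $\mathcal N$. Cut by general linear combinations of the equations, as many as the codimension of $\mathcal N$. The refined Bézout theorem [8, §12.3] then shows that this sum is at most a bounded constant $c$. Thus $\mathcal N^0_{\rm red}$ meets every finite subgroup of $\mathcal N$ in a subgroup of index at most $c$.

Starting from $\mathcal N_0=\Sigma$, define
$$L_i=(\mathcal N_i)^0_{\rm red},\qquad G(i)=G\cap L_i,\qquad \mathcal N_{i+1}=\mathcal N_i\cap N_\Sigma\bigl(G(i)\cap\Sigma_r\bigr).$$
We have $G(i)\subset\mathcal N_{i+1}$, so $(G(i):G(i+1))\le c$. The groups $L_i$ are smooth, connected and decreasing. Hence $L_{i+1}=L_i$ for some $i\le n^2$. Put $L=L_i$, $G'=G(i)$ and $Q=G'\cap\Sigma_r$. Then $G'$ has bounded index in $G$, and $Q$ is normal in $L$.

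Let $T$ be a maximal torus of $L$. Its centralizer in $L$ is $T\times V$ with $V$ unipotent. Choose a cocharacter $\lambda$ of $T$ with the same centralizer. Let $Q^+$ and $Q^-$ be the intersections of $Q$ with the unipotent subgroups of $L$ contracted by $\lambda$ and $\lambda^{-1}$. By [5, Proposition 2.1.8], applied to $Q\rtimes\mathbb G_m$, the multiplication map
$$Q^-\times\bigl(Q\cap(T\times V)\bigr)\times Q^+\to Q$$
is an open immersion. Since $Q$ has only one point, it is an isomorphism. A diagonalizable group and a unipotent group have no nontrivial common quotient, so the middle factor is $(Q\cap T)\times(Q\cap V)$. It follows that
$$(Q:Q\cap T)\le M^3<p^r .$$

Filter $Q$ and $Q\cap T$ by their intersections with $\Sigma_0,\dots,\Sigma_r$. The index is the product of the indices in the $r$ successive quotients, and each of these is a power of $p$. So for some $j<r$ the quotient $(Q\cap\Sigma_{j+1})/(Q\cap\Sigma_j)$ coincides with the corresponding quotient for $Q\cap T$, and is diagonalizable. This quotient is the first Frobenius kernel of the image of $G'$ in $\Sigma^{(j)}$. That image therefore does not contain $\alpha_p$, which proves our first claim.

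Denote the image by $\bar G\subset\Sigma^{(j)}\cong GL_n$. The Sylow $p$-subgroups of $\bar G(k)\cong G'(k)$ have order at most $M$. So $\bar G(k)$ has an abelian subgroup of order prime to $p$ and index at most $J_0(n)M^3$. This subgroup permutes the weights of $\bar G^0$ on $k^n$, and a further subgroup of index at most $n!$ centralizes $\bar G^0$. Together with $\bar G^0$, the latter generates a diagonalizable subgroup $\bar D$ of bounded index in $\bar G$.

The group $\bar D$ lies in a maximal torus of $\Sigma^{(j)}$, which is the image of a maximal torus $T_1$ of $\Sigma$. The preimage of $\bar D$ in $G'$ is then contained in $T_1\Sigma_j$, where $T_1$ has index $p^{j(n^2-n)}$. So $G'\cap T_1$ has bounded index in $G$. $\square$

**Theorem 4.2.** *For every $d$ there is a constant $J(d)$, independent of the characteristic, with the following property. Let a finite group scheme $G$ have a small action on a smooth affine variety $X$ of dimension $d$. If $X/G$ is log canonical at $\pi(x)$, then $G_x$ has a diagonalizable subgroup of index at most $J(d)$.*

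*Proof.* By Theorem 2.2, the unipotent subgroups of $G_x$ have order at most $M=2^{6d^2}$. Let $\mathfrak m$ be the maximal ideal of $\mathcal O_{X,x}$. The kernels of the actions of $G_x$ on the rings $\mathcal O_{X,x}/\mathfrak m^t$ form a decreasing sequence, which stabilizes. The limit acts trivially on $X$, so it is trivial. Hence the kernel $H$ of the action on $\mathfrak m/\mathfrak m^2$ is unipotent.

A unipotent subgroup of $G_x/H\subset GL_d$ has unipotent preimage in $G_x$, and so has order at most $M$. By Proposition 4.1, $G_x/H$ has a diagonalizable subgroup of index at most $J(d,M)$. Its preimage in $G_x$ is a split extension of it by $H$. We may therefore take $J(d)=M\cdot J(d,M)$. $\square$

**Corollary 4.3.** *Suppose in addition that $G$ fixes $x$. Then $X/G$ has a finite cover of degree at most $J(d)$ whose completion at the point above $\pi(x)$ is a toric singularity.*

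*Proof.* Take $X/D$, where $D$ is the subgroup given by Theorem 4.2. The cover has degree $(G:D)$ by [19, Theorem 2.1], and the action of $D$ on the completed local ring can be diagonalized. $\square$

*Remark.* In contrast with characteristic zero, the diagonalizable subgroup cannot always be chosen normal. Let $\alpha_p$ act on $k^{2p}$ by the derivation $\sum_{i=1}^p x_i\,\partial/\partial y_i$. Let $\mu_e$, with $e$ prime to $p$, multiply the $x_i$ by scalars and fix the $y_i$. This is a small action of $G=\alpha_p\rtimes\mu_e$. The quotient by $\alpha_p$ is canonical [18], so its tame quotient $k^{2p}/G$ is klt. A normal diagonalizable subgroup of $G$ centralizes $\alpha_p$ and is therefore trivial, while $e$ is arbitrary.

We close with the role of smallness. It cannot be dropped, since $SL_2(\mathbb F_q)$ has a polynomial ring of invariants on $k^2$. Nor is it enough that all points outside codimension 2 be regular in the sense of [19]. Let $p$ be odd and $q=p^r$, and let the $r$-th Frobenius kernel of $PGL_2$ act on $\mathfrak{sl}_2$. Every nonzero point is regular. By [19, Theorem 5.5] the quotient is the hypersurface $z^q=ab+c^2$, which is strongly $F$-regular. Yet the diagonalizable subgroups of the stabilizer of the origin have index at least $q^2$.

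For klt singularities that are not quotients of smooth varieties, our method does not decide the Cohen–Macaulay question.
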